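# Convergence of a mixed finite element–finite volume scheme to weak solutions of the compressible Navier–Stokes equations for γ > 9/8

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the upwind Crouzeix–Raviart scheme studied by Feireisl and Lukáčová-Medviďová converges, along subsequences, to a weak solution of the three-dimensional isentropic Navier–Stokes equations for every adiabatic exponent γ > 9/8. The exponent of its artificial diffusion must lie in an explicit range. The data are arbitrary with finite energy, no artificial pressure is added, and no bound on the numerical solutions is assumed. Such convergence was previously known only for γ > 3, which excludes all ideal gases. The new range includes air and monatomic gases. It is the whole range in which weak solutions are currently known to exist for general data.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain and $T>0$. We consider
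$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}S,\qquad u|_{\partial\Omega}=0. \tag{1.1}
$$
Here $p=a\rho^\gamma$ and $S=\mu\nabla u+\lambda(\operatorname{div}u)I$, with $a,\mu>0$ and $\lambda\ge0$. For a Newtonian fluid, $\lambda$ is $\mu/3$ plus the bulk viscosity. Put $P(\rho)=a\rho^\gamma/(\gamma-1)$. The data $\rho_0\ge0$ and $m_0$ satisfy $m_0=0$ where $\rho_0=0$, and
$$E_0=\int_\Omega \Big(\frac{|m_0|^2}{2\rho_0}+P(\rho_0)\Big)<\infty .$$

A *weak solution* is a pair with $0\le\rho\in L^\infty L^\gamma$, $u\in L^2H^1_0$ and $\rho|u|^2\in L^\infty L^1$ that has the following properties.

- The momentum equation holds in distributions on $[0,T)\times\Omega$, with datum $m_0$.
- After extension by zero, the continuity equation holds on $[0,T)\times\mathbb R^3$ with datum $\rho_0$. So does its renormalized form $\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0$, for all $b\in C^1[0,\infty)$ with $b'$ compactly supported.
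- For a.e. $t$, $\int(\frac12\rho|u|^2+P(\rho))(t)+\int_0^t\!\int S:\nabla u\le E_0$.

### 1.1 Known results

Weak solutions were constructed by Lions [Li] for $\gamma\ge9/5$, and by Feireisl, Novotný and Petzeltová [FNP] for $\gamma>3/2$. Very recently Hong, Peng and Zhu [HPZ] reached $\gamma>4/3$ on the torus, and remarked that their proof extends to smooth bounded domains. Liu and Zhang [LZ] reached $\gamma>9/8$ on $\mathbb R^3$. These two works pass to the limit in exact solutions of a system with artificial pressure.

Much less is known for numerical schemes. Karper [Ka] proved convergence to a weak solution for $\gamma>3$; see also [FKM, FKP]. To my knowledge this threshold has not been lowered for the evolution problem. Perrin and Saleh [PS] reach $\gamma>3/2$ for the stationary problem. Kwon and Novotný [KN] wrote that any such proof below $\gamma=3$ "would be a tremendous progress", and called the range below $3/2$ unreachable at the time.

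For $1<\gamma<2$, Feireisl and Lukáčová-Medviďová [FL] proved that the scheme below generates a measure-valued solution. This allows both oscillations and concentrations. They obtain strong convergence only as long as a smooth solution exists. The error estimates of [FLS] also require a smooth solution.

### 1.2 The scheme

Let $\Omega_h$ be polyhedra in a fixed ball, with conforming, shape-regular, quasi-uniform tetrahedral meshes of size $h$. We assume the following.

- Each compact subset of $\Omega$ lies in $\Omega_h$ for small $h$, and each compact subset of $\mathbb R^3\setminus\overline\Omega$ is disjoint from $\Omega_h$ for small $h$.
- The embedding $W^{1,1}(\Omega_h)\subset L^{3/2}(\Omega_h)$ has a uniform constant.

Examples are a Lipschitz polyhedron with $\Omega_h=\Omega$, and the usual fitted meshes of a smooth domain. The time step satisfies $\Delta t\approx h$.

The density is constant on cells. The velocity lies in the Crouzeix–Raviart space $V_h$. It is piecewise affine, and its face means $u_\sigma$ are single-valued on interior faces and zero on boundary faces. Let $\hat u$ be the cell mean of $u$, let $m=\rho\hat u$, and let $\nabla_h$ be the cellwise gradient.

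For an interior face $\sigma=K|L$, with unit normal $n_{KL}$ pointing into $L$, put
$$u_{KL}=u_\sigma\cdot n_{KL},\qquad d=\max\{h^\alpha,|u_{KL}|\},\qquad q_{KL}=\tfrac12(d+u_{KL})\ge0 .$$
For a cellwise constant function $f$ define
$$(\mathcal Lf)^n_K=\frac{f^n_K-f^{n-1}_K}{\Delta t}+\frac1{|K|}\sum_{\sigma=K|L}|\sigma|\,(q^n_{KL}f^n_K-q^n_{LK}f^n_L).$$
The scheme of [FKM, FL] is, at each time level $n\ge1$,
$$\mathcal L\rho=0,\qquad \int\mathcal Lm\cdot\varphi+\int(S-pI):\nabla_h\varphi=0\quad\text{for all }\varphi\in V_h, \tag{1.2}$$
where $S$ is formed with $\nabla_hu$. Discrete functions take their level-$n$ value on $((n-1)\Delta t,n\Delta t]$ and vanish outside $\Omega_h$.

We assume that $\rho_h^0>0$, that $(\rho^0_h,m^0_h)\to(\rho_0,m_0)$ in $L^1$, and that the discrete initial energies tend to $E_0$. Such data always exist. Take the cell means of $\rho_0+h$, interpolate $C_c^\infty$ approximations of $m_0/\rho_0$ in $L^2(\rho_0\,dx)$, and use a diagonal argument.

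### 1.3 The main result

Define
$$\alpha_*(\gamma)=\frac{(2\gamma-1)^2}{8\gamma-4\gamma^2-1}-1\quad\text{for }\tfrac98<\gamma\le\tfrac32,\qquad \alpha_*(\gamma)=1\quad\text{for }\gamma\ge\tfrac32 .$$

**Theorem 1.** *Let $\gamma>9/8$ and $-1<\alpha<\alpha_*(\gamma)$. The scheme (1.2) has solutions with positive density. For every sequence of such solutions with $h\to0$, there are a subsequence and a weak solution $(\rho,u)$ of (1.1) such that*
$$\rho_h\to\rho\ \text{ and }\ m_h\to\rho u\ \text{ strongly in }L^1((0,T)\times\mathbb R^3),\qquad \nabla_hu_h\rightharpoonup\nabla u\ \text{ in }L^2 .$$
*On compact subsets of $(0,T)\times\Omega$, moreover, $\rho_h\to\rho$ in $L^\gamma$ and $\sqrt{\rho_h}\,\hat u_h\to\sqrt\rho\,u$ in $L^2$.*

For these parameters, therefore, the measure-valued solutions of [FL] have no oscillations of density or momentum and no interior concentrations.

The interval for $\alpha$ is never empty. It contains positive values, as used in [FL], when $\gamma>(3+\sqrt5)/4\approx1.309$. For example, $\alpha_*(4/3)=2/23$, $\alpha_*(7/5)=22/59$ and $\alpha_*(5/3)=1$. A negative $\alpha$ means stronger diffusion, of size $h^{1+\alpha}\to0$. Such values are also allowed in [FLSY].

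Theorem 1 also gives a new existence result: weak solutions with no-slip boundary conditions exist for all $\gamma>9/8$ in smooth bounded domains and in Lipschitz polyhedra. The theorem does not cover $1<\gamma\le9/8$, or pure upwinding without the term $h^\alpha$.

### 1.4 Method and credits

There are two obstacles.

**Concentration of kinetic energy.** For $\gamma\le3/2$ the energy does not exclude it. As in [LZ], we exclude it by a fractional bound on the momentum, derived from a determinant estimate. Such estimates originate in Serre's compensated integrability [Se], and were adapted to viscous flow in [HPZ, LZ]. The scheme needs a local version that tolerates stress errors which are small only in $L^1$. We prove one in Section 3 by induction on scales, in the spirit of [Gu].

**Numerical diffusion in the renormalized equation.** For small $\gamma$ one must truncate the density. The truncated equation then contains a numerical source that is merely bounded in $L^1$, and the usual test function for the effective viscous flux cannot handle it. In Section 5 we also truncate the potential $\Delta^{-1}\operatorname{div}m$, at an arbitrarily small height. This adapts an idea of Boccardo and Murat [BM]. The last step follows [FNP].

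No theorem of [HPZ] or [LZ] is used.

**Notation.** Constants in $\lesssim$ are independent of $h$ and of the scale $r$. We write $\|\cdot\|_q$ for spatial norms, and $\|\cdot\|_{L^q}$ and $\iint$ for space-time norms and integrals. Set
$$\kappa=h^{1+\alpha},\qquad \beta=1-\frac{2+\alpha}{2\gamma}.$$
The hypotheses give $\alpha<1$ and $\beta>0$. For $\gamma\le3/2$ they give
$$(1+\alpha)\frac{3-2\gamma}{2\gamma-1}<\min\{\beta,3/8\}. \tag{1.3}$$
Indeed, the inequality with $\beta$ is equivalent to $\alpha<\alpha_*$. The left side is then at most $y/(y+2)\le1/3$, where $y=(2\gamma-1)(3-2\gamma)\le1$.

## 2. The scheme as a perturbed Navier–Stokes system

We omit the index $h$ until Section 5.

### 2.1 Stability

Write $b(z|y)=b(z)-b(y)-b'(y)(z-y)$. Multiply $\mathcal L\rho=0$ by $b'(\rho)$ and use $q_{KL}-q_{LK}=u_{KL}$. This gives
$$\mathcal Lb(\rho)+(\rho b'(\rho)-b(\rho))\operatorname{div}_hu+D_b=0, \tag{2.1}$$
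$$(D_b)_K=\frac{b(\rho_K^{n-1}|\rho_K^n)}{\Delta t}+\frac1{|K|}\sum_{\sigma=K|L}|\sigma|q_{LK}\,b(\rho_L|\rho_K).$$
Subtracting $\hat u\,\mathcal L\rho$ from $\mathcal Lm$ gives
$$(\mathcal Lm)_K=\rho_K^{n-1}\frac{\hat u_K^n-\hat u_K^{n-1}}{\Delta t}+\frac1{|K|}\sum_{\sigma=K|L}|\sigma|q_{LK}\rho_L(\hat u_K-\hat u_L). \tag{2.2}$$
Hence $\mathcal Lm\cdot\hat u=\mathcal L(\frac12\rho|\hat u|^2)+D_{\rm kin}$, where
$$2(D_{\rm kin})_K=\rho_K^{n-1}\frac{|\hat u_K^n-\hat u_K^{n-1}|^2}{\Delta t}+\frac1{|K|}\sum_{\sigma=K|L}|\sigma|q_{LK}\rho_L|\hat u_K-\hat u_L|^2 .$$
Take $\varphi=u$ in (1.2) and $b=P$ in (2.1). With $E^n=\int(\frac12\rho^n|\hat u^n|^2+P(\rho^n))$, we obtain the known energy identity
$$E^n+\int_0^{n\Delta t}\!\!\int\big(S:\nabla_hu+D_P+D_{\rm kin}\big)=E^0. \tag{2.3}$$

The same computation proves solvability. For given $u^n$, the mass equation is a linear system with an M-matrix. It has a unique positive solution, which depends continuously on $u^n$. The momentum residual tested with $u^n$ is at least $\mu\|\nabla_hu^n\|_2^2-E^{n-1}/\Delta t$. By Brouwer's theorem the residual has a zero.

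By (2.3) and the Sobolev inequality in $V_h$,
$$\sup_t\int(\rho^\gamma+\rho|\hat u|^2)+\int_0^T\big(\|\nabla_hu\|_2^2+\|u\|_6^2\big)\lesssim1. \tag{2.4}$$

Fix a smooth concave function $T_1$ with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. Put
$$T_k(z)=kT_1(z/k),\qquad L_k(z)=z\int_1^zT_k(y)y^{-2}dy .$$
Then $zL_k'-L_k=T_k$ and $L_k''=T_k'/z\ge0$. Integrating (2.1) with $b=L_1$ gives $\iint D_{L_1}\lesssim1$. Since $(P+L_1)''\gtrsim z^{-1}+z^{\gamma-2}$,
$$\iint|D_b|\lesssim\sup_{z>0}\frac{|b''(z)|}{z^{-1}+z^{\gamma-2}}. \tag{2.5}$$

Let $[f]$ denote the jump across an interior face. The subscripts $+$ and $-$ refer to the adjacent cells with the larger and the smaller density. Put
$$\varpi=q_{KL}\rho_K+q_{LK}\rho_L\in[d\rho_-,d\rho_+].$$
We identify a nonnegative face quantity with the cell function obtained by summing it over the interior faces of each cell.

If $b''=z^{s-2}$, then $b(z|y)\gtrsim\max(z,y)^{s-2}(z-y)^2$. Therefore (2.3) and (2.5) give
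$$\iint\big(d\,\rho_+^{s-2}[\rho]^2+\varpi|[\hat u]|^2\big)\lesssim h\qquad(1\le s\le\gamma). \tag{2.6}$$
The same bound holds for jumps in time, with $d=1$ and $\varpi=\rho^{n-1}$. Now use
$$[m]=\rho_-[\hat u]+[\rho]\hat u_+ \tag{2.7}$$
and the Cauchy–Schwarz inequality, with $s=1$. We find
$$\|[m]\|_{L^1}+\|[\sqrt\rho\,]\|_{L^2}\lesssim h\kappa^{-1/2}\to0. \tag{2.8}$$
The corresponding norms of the time jumps are $O(h^{1/2})$.

For cellwise constant $f$, the embedding $BV\subset L^{3/2}$ applied to $f^4$ gives $\|f\|_6\lesssim h^{-1}\|[f]\|_2+\|f\|_2$. Take $f=\rho^{\gamma/2}$, use (2.6), and then use the inverse inequality. As in [FL], this yields
$$\int_0^T\|\rho\|_{3\gamma}^\gamma\lesssim\kappa^{-1},\qquad h\|\sqrt\rho\|_{L^2_tL^\infty_x}\lesssim h^\beta. \tag{2.9}$$

### 2.2 Consistency

Let $\tilde f(t)=\frac1{\Delta t}\int_{t-\Delta t}^tf$ be the piecewise linear interpolant in time. On $\Omega_h$ put
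$$A=m\otimes\hat u+(1+p)I .$$
Let $A^\#$ be, on each cell, the sum of the values of $A$ on that cell and its face neighbours.

**Lemma 2.** *In the sense of distributions,*
$$\partial_t\tilde\rho+\operatorname{div}(m+j_1+j_2)=0\quad\text{in }(0,T)\times\mathbb R^3, \tag{2.10}$$
$$\partial_t\tilde m+\operatorname{div}(A-S+F)=0\quad\text{in }(0,T)\times\Omega_h. \tag{2.11}$$
*Here $\|j_1\|_{L^1_tL_x^{2\gamma/(\gamma+1)}}\lesssim h^\beta$ and $\|j_2\|_{L^1}\lesssim(h+\kappa)^{1/2}$. There is a function $e\ge0$ such that, for all unit vectors $\xi$,*
$$|F^{\mathsf T}\xi|\lesssim e+(e\,A^\#\xi\cdot\xi)^{1/2},\qquad \iint e\lesssim\kappa+h^\beta+h^{3/8}. \tag{2.12}$$

*Proof.* Let $\psi_{K\sigma}=\frac{|\sigma|}{3|K|}(x-x_{K\sigma})$, where $x_{K\sigma}$ is the vertex of $K$ opposite $\sigma$. This Raviart–Thomas field is uniformly bounded. Its normal component is $1$ on $\sigma$ and $0$ on the other faces of $K$. On $K$ define $U=\sum_\sigma u_{KL}\psi_{K\sigma}$ and
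$$J(f)=\sum_{\sigma=K|L}(q_{KL}f_K-q_{LK}f_L)\psi_{K\sigma}=fU+\sum_{\sigma=K|L}q_{LK}(f_K-f_L)\psi_{K\sigma}. \tag{2.13}$$
Then $\mathcal Lf=\partial_t\tilde f+\operatorname{div}J(f)$ on $\mathbb R^3$. Also $|U-\hat u|\lesssim h|\nabla_hu|$, because the reconstruction reproduces constant vectors.

*The mass equation.* Take $j_1=\rho(U-\hat u)$, and let $j_2$ be the last sum in (2.13) with $f=\rho$. The bound on $j_1$ follows from (2.4) and (2.9). These also give $\iint|u_{KL}|\rho_+\lesssim1$. So (2.6) with $s=1$ gives
$$\|j_2\|_{L^1}^2\lesssim h\iint d\rho_+\lesssim h+\kappa .$$

*The momentum equation.* Let $\varphi\in C_c^\infty(\Omega_h)$, and let $\Pi\varphi\in V_h$ have the same face means. With $x_K$ the barycentre of $K$, the divergence theorem gives
$$\int_K\nabla\Pi\varphi=\int_K\nabla\varphi,\qquad \int_K\Pi\varphi=\frac{|K|}4\sum_{\sigma\subset\partial K}\varphi_\sigma=\int_K\Big(\varphi+\frac13((x-x_K)\cdot\nabla)\varphi\Big).$$
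Testing (1.2) with $\Pi\varphi$ therefore gives (2.11), where on $K$
$$F=m\otimes(U-\hat u)+\sum_{\sigma=K|L}q_{LK}(m_K-m_L)\otimes\psi_{K\sigma}-\tfrac13\mathcal Lm\otimes(x-x_K).$$
By (2.2) and (2.7),
$$|F^{\mathsf T}\xi|\lesssim h|m||\nabla_hu|+\rho^{n-1}|\hat u^n-\hat u^{n-1}|+\sum_\sigma\big(\varpi|[\hat u]|+d|[\rho]|\,|\hat u_+\cdot\xi|\big).$$
The first two terms have $L^1$ norms $O(h^\beta)$ and $O(h^{1/2})$. We include them in $e$.

Consider the faces with $d=|u_{KL}|>h^\alpha$. On these, $\iint\varpi|[\hat u]|\lesssim h^{1/2}$ by (2.6). If $d>2|\hat u_+|$, then $d\lesssim h|\nabla_hu|_+$, so $d|[\rho]||\hat u_+|$ contributes $O(h^\beta)$. If $d\le2|\hat u_+|$, then (2.6) with $s=9/8$ bounds its contribution by
$$h^{1/2}\Big(\iint\rho^{7/8}|\hat u|^3\Big)^{1/2}\lesssim h^{1/2}\Big(\int_0^T\|\hat u\|_{10}^{5/4}\Big)^{1/2}\lesssim h^{3/8}.$$
Here we used Hölder's inequality, (2.4), and $\|\hat u\|_{10}\lesssim h^{-1/5}\|\hat u\|_6$. We include all these terms in $e$ too.

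On the remaining faces $d=h^\alpha$. Add to $e$ the quantity $e_\sigma=h^\alpha(d[\rho]^2/\rho_++\varpi|[\hat u]|^2)$, whose integral is $O(\kappa)$. Then
$$\varpi|[\hat u]|+d|[\rho]|\,|\hat u_+\cdot\xi|\lesssim e_\sigma^{1/2}\big(\rho_++\rho_+(\hat u_+\cdot\xi)^2\big)^{1/2}\lesssim(e_\sigma A^\#\xi\cdot\xi)^{1/2}.\qquad\square$$

## 3. A local determinant inequality with errors

This section is independent of the scheme. For a positive definite matrix $G$, let
$$\mathcal E(x_0,G)=\{x:G(x-x_0)\cdot(x-x_0)<1\}.$$
A *cylinder* is a set $Z=(t_0-s,t_0+s)\times\mathcal E(x_0,G)$. We write $2Z$ and $2\mathcal E$ for the concentric doubles. Fix $Z_0=(t_0-\ell,t_0+\ell)\times B_\ell(x_0)$ with $\ell\le1$.

**Proposition 3.** *Let $0<r<1$ and $r^{3/2}\le\tau\le\ell$. On $\overline{2Z_0}$, let $m,A,R$ be smooth with $A$ symmetric, and let $p\ge1$ and $g,e\ge0$ be continuous. Assume, for all unit vectors $\xi$:*

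1. *$\partial_tm+\operatorname{div}(A+R)=0$.*
2. *$A\gtrsim pI$ and $(m\cdot\xi)^2\lesssim p\,A\xi\cdot\xi$.*
3. *$|R\xi\cdot\xi|\lesssim g+e+(e\,A\xi\cdot\xi)^{1/2}$.*
4. *$\operatorname{tr}A\lesssim r^{-3}$ and $\sup_t\int\operatorname{tr}A+\iint(g^2+e)\lesssim1$.*
5. *$A(t,x)\lesssim A(t',x')$ whenever $|t-t'|\le\tau$ and $|x-x'|\le r$.*

*Then for every $\varepsilon>0$,*
$$\iint_{Z_0}p\,(\operatorname{tr}A)^{1/2}\le C_\varepsilon\, r^{-\varepsilon}\Big(r^{-3/4}+r^{-3/2}\iint_{2Z_0}e\Big). \tag{3.1}$$
*The constant depends only on $\varepsilon$, $\ell$ and the constants in the hypotheses.*

The test functions come from the next lemma. Its proof uses the logarithmic Laplace transform, a device familiar from [Kl1].

**Lemma 4.** *Let $\pi$ be a probability measure on $B_1$, and let $N\ge4$. There are $\phi\in C_c^\infty(B_2)$ and finitely many ellipsoids $\mathcal E_i=\mathcal E(x_i,G_i)$ covering $B_1$ such that*
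$$G_i\ge NI,\quad 2\mathcal E_i\subset B_2,\quad \sum_i1_{2\mathcal E_i}\le C,\quad |\nabla\phi|\le C,\quad |D^2\phi|\le CN,$$
$$\sum_i\big(\pi(\mathcal E_i)|\mathcal E_i|\big)^{1/3}G_i1_{2\mathcal E_i}\le C(D^2\phi+CI). \tag{3.2}$$
*The constant $C$ is absolute.*

*Proof.* We use two published facts.

- There is a convex function $\psi$ on $B_1$ whose gradient pushes normalized Lebesgue measure forward to $\pi$ [Br].
- A log-concave probability density $e^{-V}$ on $\mathbb R^3$ with mean zero and identity covariance satisfies $V(0)\le C$ and $V(z)\ge c|z|-C$, with absolute constants [LV, Kl2].

Put
$$\Psi(x)=\log\int_{B_1}e^{N(x\cdot y-\psi(y))}dy,\qquad H=D^2\Psi .$$
Let $\mathbb P_x$ be the log-concave probability measure proportional to the integrand, and let $y_x$ be its mean. Then $\nabla\Psi=Ny_x$ and $0<H=N^2\operatorname{Cov}\mathbb P_x\le N^2I$.

Fix $x$. Under $\mathbb P_x$, the variable $z=NH(x)^{-1/2}(y-y_x)$ has a density $e^{-V}$ as above. The measure $\mathbb P_{x'}$ is obtained from it by multiplying by $e^{\xi\cdot z}$ and normalizing, where $\xi=H(x)^{1/2}(x'-x)$. By the exponential decay, there is an absolute $c_0\in(0,\min\{1,c/2\})$ such that
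$$|\xi|\le c_0\quad\Longrightarrow\quad\tfrac12H(x)\le H(x')\le2H(x).$$

Moreover, $\nabla V(z)=H(x)^{1/2}(\nabla\psi(y)-x)$. If $|\nabla V(z)|\le c_0$, convexity gives $c|z|-C\le V(0)+c_0|z|$, so $|z|\le C$. The push-forward property now yields
$$\pi\{x':|H(x)^{1/2}(x'-x)|\le c_0\}\le CN^{-3}\det H(x)^{1/2}.$$

Set $G(x)=100c_0^{-2}(H(x)+NI)$ and $\mathcal E_x=\mathcal E(x,G(x))$. We have shown that
$$\pi(\mathcal E_x)|\mathcal E_x|\le CN^{-3},\qquad \tfrac12G(x)\le G(x')\le2G(x)\quad\text{for }x'\in10\mathcal E_x.$$
Choose a maximal family of points $x_i\in B_1$ for which the sets $\frac14\mathcal E_{x_i}$ are disjoint. By the comparability of $G$, the ellipsoids $\mathcal E_i=\mathcal E_{x_i}$ cover $B_1$. A comparison of volumes shows that their doubles have bounded overlap. These doubles lie in $B_{3/2}$.

The function $\phi_0=(\Psi-\Psi(0))/N+|x|^2/2$ satisfies $|\nabla\phi_0|\le3$ on $B_2$. Its Hessian is a fixed multiple of $G(x)/N$. Multiplying $\phi_0$ by a nonnegative cutoff equal to $1$ on $B_{3/2}$ gives $\phi$. $\square$

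*Proof of Proposition 3.* Call a cylinder $Z$ *admissible* if $2Z\subset2Z_0$ and $s\ge\tau$. For such $Z$ define
$$\pi(Z)=\tau^{1/2}\iint_Zp\,(\operatorname{tr}A)^{1/2},\qquad 
\omega(Z)=\tau^{1/2}\iint_{2Z}\big(r^{-3/4}(\operatorname{tr}A+g^2)+r^{-3/2}e\big).$$
In this proof a bar denotes the mean over $2Z$. Put
$$A'=A+(g+e)I,\qquad \Theta=s^{-2}\bar p+\overline{A'}:G,\qquad \mathcal B(Z)=|\mathcal E|^{1/3}|2Z|\,\Theta .$$
Let $a_1\ge a_2\ge a_3$ be the semi-axes of $\mathcal E$, and let $\Lambda_j=\Theta a_j^2$. Then
$$\mathcal B(Z)^{3/2}\approx|Z|(s\Lambda_1\Lambda_2\Lambda_3)^{1/2},\qquad 1\le\bar p\lesssim\Lambda_3. \tag{3.3}$$

**Step 1: if $|Z|\le r^{18}$, then $\pi(Z)\lesssim\mathcal B(Z)^{3/2}$.**

Suppose first that $a_1\le r$. Cut $Z$ into pieces $Z'$ of duration between $\tau$ and $2\tau$. On each piece, $A$ is comparable to a constant matrix by hypothesis 5. The arithmetic–geometric mean inequality gives
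$$p(\operatorname{tr}A)^{1/2}\lesssim(\det A)^{1/2}\lesssim|\mathcal E|(A:G)^{3/2}.$$
Thus $\pi(Z')\lesssim(|\mathcal E|^{1/3}\iint_{Z'}A:G)^{3/2}$. Summing over the pieces proves the claim.

Suppose now that $a_1>r$. Since $s\ge r^{3/2}$, we have $a_3\lesssim r^{11/2}$. By (3.3) and hypothesis 4,
$$\mathcal B(Z)^{3/2}\gtrsim|Z|\tau^{1/2}a_1/a_3\gtrsim|Z|\tau^{1/2}r^{-9/2}\gtrsim\pi(Z).$$

**Step 2: one change of scale.**

Fix an integer $N\ge4$. We claim that each admissible $Z$ satisfies one of two alternatives. The first is $\pi(Z)\le C_N\omega(Z)$. The second is that $Z$ is covered, up to a null set, by admissible cylinders $Z_i$ with
$$|Z_i|\le|Z|/N,\qquad \sum_i1_{2Z_i}\le C1_{2Z},$$
$$\sum_i\pi_i^{1/3}\mathcal B(Z_i)\le C\mathcal B(Z)+C_N\omega(Z)^{2/3},\qquad \pi_i:=\frac{\pi(Z_i\cap Z)}{\pi(Z)}. \tag{3.4}$$
Here $C$ does not depend on $N$.

If $G'\ge4G$, a maximal separated set gives a cover of $\mathcal E$ by translates of $\mathcal E(0,G')$ whose doubles lie in $2\mathcal E$ and have bounded overlap. We call this *subdividing with $G'$*. There are four cases.

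*Case 1: some $\xi$ satisfies $G^{-1}\xi\cdot\xi=1$ and $\overline{A'}\xi\cdot\xi\le N^{-2}\Theta$.*

Subdivide with $G'=4(G+N^2\xi\otimes\xi)$. The volume drops by a factor of at least $N$, and $\overline{A'}:G'\le8\Theta$. Hence $\sum\mathcal B(Z_i)\le C\mathcal B(Z)$.

*Case 2: $s\ge N\tau$ and $s^{-2}\bar p\le N^{-2}\Theta$.*

Cut the time interval into $N$ equal parts. Again $\sum\mathcal B(Z_i)\le C\mathcal B(Z)$.

*Case 3: $\bar g+\bar e\le N^{-2}\Lambda_3$.*

In the coordinates $G^{1/2}(x-x_0)$, apply Lemma 4 to the normalized spatial marginal $\pi'$ of $\pi|_Z$. In the original coordinates we get $\nabla\phi\otimes\nabla\phi\le CG$ and
$$\sum_i\Big(\pi'(\mathcal E_i)\frac{|\mathcal E_i|}{|\mathcal E|}\Big)^{1/3}G_i1_{2\mathcal E_i}\le C(D^2\phi+CG)\le CNG. \tag{3.5}$$
At each point we can write $D^2\phi=\sum_{j=1}^3c_j\xi_j\otimes\xi_j$, with $\sum\xi_j\otimes\xi_j=G$ and $|c_j|\le CN$.

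Take a cutoff $0\le\chi(t)\le1$ supported in $|t-t_0|<2s$, equal to $1$ for $|t-t_0|\le3s/2$, and with $|\chi'|\le C/s$. Test the equation with $\chi\nabla\phi$. Hypotheses 2 and 3 give
$$\iint\chi A:D^2\phi\le C\iint_{2Z}\Big(\frac{(p\,A:G)^{1/2}}{s}+N\frac{g+e}{a_3^2}+N\frac{(e\,A:G)^{1/2}}{a_3}\Big)\le C|2Z|\Theta. \tag{3.6}$$
The last step uses the Cauchy–Schwarz inequality and the assumption of this case.

If $s\ge2\tau$, let the $Z_i$ be the products of the ellipsoids with the two halves of the time interval. Then $\chi=1$ on each $2Z_i$. If $s<2\tau$, keep the whole time interval. By hypothesis 5, integrals of $A:G_i$ over the doubled interval are then bounded by a constant times those over the original interval.

In both situations, (3.5) and (3.6) bound the contribution of $A$ to (3.4) by $C\mathcal B(Z)$. The contribution of $g+e$ is bounded using the last inequality in (3.5). That of $s^{-2}p$ is bounded using the overlap.

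*Case 4: none of the above holds.*

In this case constants may depend on $N$. The failure of Cases 1 and 3 gives
$$\Lambda_1\lesssim\overline{\operatorname{tr}A}+\bar g+\bar e,\qquad \bar p\lesssim\Lambda_3\lesssim\bar g+\bar e .$$
If $\bar e\ge\bar g$, then $\pi(Z)\lesssim\tau^{1/2}r^{-3/2}|Z|\bar p\lesssim\omega(Z)$. This is the first alternative.

Assume $\bar e<\bar g$, and put $W=\overline{\operatorname{tr}A}+\bar g^2\gtrsim1$. Then $\Lambda_2\le\Lambda_1\lesssim W$ and $\Lambda_3\lesssim W^{1/2}$. We show that
$$s\Lambda_1\Lambda_2\Lambda_3\lesssim\tau r^{-3/2}W^2. \tag{3.7}$$
Recall that $\tau r^{-3/2}\ge1$. If $\overline{\operatorname{tr}A}\le\bar g$, the left side is $O(W^{3/2})$, and (3.7) follows. Otherwise hypothesis 4 gives
$$\Lambda_1\lesssim\min\{r^{-3},(a_1a_2a_3)^{-1}\}.$$
There are then two possibilities.

- If $s<N\tau$, then $s\Lambda_1^{1/2}\lesssim\tau r^{-3/2}$ and $\Lambda_1^{1/2}\Lambda_2\Lambda_3\lesssim W^2$.
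- If $s\ge N\tau$, the failure of Case 2 gives $s^2\lesssim\bar p/\Theta\lesssim a_3^2$. Since $a_1a_2\ge a_3^2\Lambda_2/\Lambda_3$, we also have $a_3^3\lesssim\Lambda_3/(\Lambda_1\Lambda_2)$. Thus $s\Lambda_1\Lambda_2\Lambda_3\lesssim(\Lambda_1\Lambda_2)^{2/3}\Lambda_3^{4/3}\lesssim W^2$.

This proves (3.7). By (3.3), $\mathcal B(Z)^{3/2}\lesssim\omega(Z)$. Subdividing with $NG$ now gives (3.4).

**Step 3: iteration.**

Take $L=(1+C_N)^{3/2}$. Let $\mathcal K(V)$ be the supremum of $\pi(Z)/(\mathcal B(Z)^{3/2}+L\omega(Z))$ over admissible $Z$ with $|Z|\le V$. In the second alternative, $1\le\sum\pi_i\le C$ and $\sum\omega(Z_i)\le C\omega(Z)$. So (3.4) and Hölder's inequality give
$$\pi(Z)^{2/3}\le\sum_i\pi_i^{1/3}\pi(Z_i)^{2/3}\le C\,\mathcal K(V/N)^{2/3}\big(\mathcal B(Z)+(L\omega(Z))^{2/3}\big).$$
Hence $\mathcal K(V)\le\max\{1,C\mathcal K(V/N)\}$, with $C$ independent of $N$. By Step 1,
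$$\mathcal K(|Z_0|)\lesssim r^{-18\log C/\log N}.$$
Choose $N$ so large that $18\log C/\log N\le\varepsilon$. Since $\mathcal B(Z_0)\lesssim1\le\tau^{1/2}r^{-3/4}$, inequality (3.1) follows. $\square$

## 4. The momentum estimate

We return to the scheme. Let $f_r(t,x)$ denote the mean of $f(t,\cdot)$ over $B_r(x)$.

**Proposition 5.** *There is $\delta>0$ such that, for each compact $Q\subset(0,T)\times\Omega$ and all small $h$,*
$$\big\||m|_r\big\|_{L^2(Q)}\le C_Q\,r^{-1+\delta}\qquad(0<r\le1).$$

*Proof.* It suffices to treat small $r$ and $Q=\frac12Z_0$, where $\overline{4Z_0}\subset(0,T)\times\Omega$. Put $k=\rho|\hat u|^2$. Since $(|m|_r)^2\le\rho_rk_r$, we must bound
$$X=r^2\iint_{Z_0/2}\rho_rk_r$$
by a positive power of $r$. For $\gamma>3/2$ this follows from $\rho_r\lesssim r^{-3/\gamma}$. So let $\gamma\le3/2$, and fix a small $\varepsilon>0$.

*Small scales.* Suppose $r^{2\gamma-1-\varepsilon}\le\kappa$. Use $\rho_r\lesssim r^{-1/\gamma}\|\rho\|_{3\gamma}$ and (2.9). They give
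$$X\lesssim(r^{2\gamma-1}/\kappa)^{1/\gamma}\le r^{\varepsilon/\gamma}.$$

*Large scales.* Suppose $\kappa<r^{2\gamma-1-\varepsilon}$. If $\varepsilon$ is small enough, then $\beta>0$ and (1.3) imply
$$h+\kappa\lesssim r^{1+\varepsilon},\qquad \kappa+h^\beta+h^{3/8}\lesssim r^{3-2\gamma+\varepsilon}. \tag{4.1}$$
Put $\tau=\max\{r^{3/2},\Delta t\}\lesssim r$. Let $\langle f\rangle$ be the space-time convolution of $f$ with the probability density
$$\eta(t,x)=c\,\chi(t,x)\exp\Big(-\sqrt{1+t^2/\tau^2+|x|^2/r^2}\Big).$$
Here $0\le\chi\le1$ is a fixed smooth cutoff, supported in $(-\ell,\ell)\times B_\ell$ and equal to $1$ near the origin. For shifts $z'$ of size $O(\tau)$ in time and $O(r)$ in space,
$$\eta(z+z')\lesssim\eta(z)+1. \tag{4.2}$$
Indeed, where $\chi\ne1$ the exponential factor is $O(e^{-c'/r})$.

We apply Proposition 3 with
$$\langle\tilde m\rangle,\quad\langle A\rangle,\quad\langle F-S\rangle,\quad\langle1+p\rangle,\quad\langle|S|\rangle,\quad\langle e\rangle$$
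in place of $m,A,R,p,g,e$. Hypothesis 1 is (2.11). Hypothesis 4 follows from (2.4) and (2.12).

Since $\langle A\rangle\ge I$, (4.2) gives hypothesis 5. It also gives $\langle A^\#\rangle+\langle\tilde A\rangle\lesssim\langle A\rangle$ and $\langle\tilde\rho\rangle\lesssim\langle1+p\rangle$. Hypotheses 2 and 3 then follow from (2.12) and the Cauchy–Schwarz inequality.

Put $y=r^2\langle1+\rho\rangle$. By Jensen's inequality, (3.1) and (4.1), for every $\varepsilon'>0$,
$$\iint_{Z_0}y^\gamma\langle k\rangle\lesssim r^{2\gamma-3/2}\iint_{Z_0}\langle1+p\rangle(\operatorname{tr}\langle A\rangle)^{1/2}\lesssim r^{-\varepsilon'}\big(r^{2\gamma-9/4}+r^\varepsilon\big). \tag{4.3}$$
Since $\gamma>9/8$, the right side is bounded by a positive power of $r$ when $\varepsilon'$ is small.

It remains to remove the time average. We claim that
$$\rho_r\lesssim\langle\rho\rangle+r^{1/2}\langle|m|+|j_1|+|j_2|\rangle. \tag{4.4}$$
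If $\tau=\Delta t$, this holds because $\rho$ is constant on each time step. Otherwise $\tau=r^{3/2}>\Delta t$, and $\rho(t)=\tilde\rho(t')$ for some $t'\in[t,t+\tau]$. Test (2.10) with a bump function at scale $r$ and integrate from $t''$ to $t'$. Averaging over $t''\in(t-\tau,t)$ gives (4.4).

Next, $r^{5/2}\langle|m|\rangle\le r^{5/2}\langle\rho\rangle^{1/2}\langle k\rangle^{1/2}\lesssim y^{1/2}$. Use (4.4), the bound $\sup_t\int k_r\lesssim1$, and the bounds on $j_1,j_2$ in Lemma 2. We obtain
$$X\lesssim\iint_{Z_0/2}(y+y^{1/2})k_r+r^{-(3-2\gamma)/(2\gamma)}h^\beta+r^{-1/2}(h+\kappa)^{1/2}.$$
The last two terms are $O(r^{\varepsilon/2})$ by (4.1). By (4.2), $y$ changes by a bounded factor over times of order $\tau$. Fubini's theorem therefore bounds the first term by $C\iint_{Z_0}(y+y^{1/2})\langle k\rangle$. Hölder's inequality and (4.3) finish the proof. $\square$

## 5. Passage to the limit

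We restore the index $h$ and pass to subsequences freely. Bars now denote weak limits, and $\rho,u$ are the weak limits of $\rho_h,u_h$. The letter $q$ denotes an exponent greater than $1$, which may decrease from line to line. "Locally" refers to compact subsets of $(0,T)\times\Omega$. Let $\vartheta_r$ be a standard even spatial mollifier.

### 5.1 Preparations

Put $v_h=u_h*\vartheta_h$ and $M_h=\tilde m_h$. The jumps of $u_h$ have zero face means and are bounded by $Ch$ times the adjacent gradients. This gives the standard estimates
$$\|v_h\|_{L^2H^1}\lesssim1,\qquad \|v_h-u_h\|_{L^2}+\|\nabla v_h-\nabla_hu_h\|_{L^2H^{-1}}\lesssim h. \tag{5.1}$$
So $\nabla_hu_h\rightharpoonup\nabla u$. Since $u$ vanishes outside $\Omega$, we have $u\in L^2H^1_0(\Omega)$. The bound on the time jumps gives $M_h-m_h\to0$ in $L^1$.

**Lemma 6.** *There are $q_0\in(3/2,2)$ and $\delta'>0$ with the following property. For each compact $Q\subset(0,T)\times\Omega$ and each $f\in\{|m_h|,|M_h|,|\overline m|\}$,*
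$$\iint_Qf|w-w*\vartheta_r|\lesssim r^{\delta'}\|\nabla w\|_{L^{q_0}},\qquad \iint_Qf|w|\lesssim\|w\|_{L^{q_0}W^{1,q_0}}. \tag{5.2}$$

*Proof.* Proposition 5 passes to time averages and weak limits. Interpolate it with $f_r\lesssim r^{-3}$. For a conjugate exponent $q_0'$ slightly above $2$, this gives $\|(1_Qf)_r\|_{L^{q_0'}}\lesssim r^{-1+\delta'}$. The first estimate now follows from Fubini's theorem and the pointwise Poincaré inequality
$$|w-w*\vartheta_r|\lesssim\sum_{j\ge0}2^{-j}r\,|\nabla w|_{2^{-j}r}.$$
The second follows by taking $r=1$. $\square$

Take $w=|v_h|^{2/q_0}$ in (5.2), and recall that $m_h$ is bounded in $L^{2\gamma/(\gamma+1)}$. By Hölder's inequality, $m_h\otimes v_h$ and $M_h\otimes v_h$ are locally bounded in $L^q$. Their difference tends to zero in measure.

The tensors $F_h$ and $m_h\otimes(\hat u_h-v_h)$ are $O(h^c)$ in $L^1$ for some $c>0$, by (2.12), (2.9) and (5.1). They are $O(h^{-C})$ in $L^\infty$ by inverse inequalities. Hence they tend to zero in $L^q$. We conclude that
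$$\partial_tM_h+\operatorname{div}\mathbb T_h=0,\qquad \mathbb T_h=M_h\otimes v_h+p_hI-S_h+F_h', \tag{5.3}$$
where $F_h'\to0$ locally in $L^q$.

Let $b\in C^2[0,\infty)$, with $b(0)=0$ and $b'$ compactly supported. Put $B_h=b(\rho_h)$. Then $|b(z)-b(y)|\lesssim|\sqrt z-\sqrt y|$. By (2.8), $[B_h]\to0$ and $B_h-\tilde B_h\to0$ in $L^2$. Equations (2.1) and (2.13) give, on $(0,T)\times\mathbb R^3$,
$$\partial_t\tilde B_h+\operatorname{div}(\tilde B_hv_h+j_h)=g_h,\qquad g_h=(b(\rho_h)-\rho_hb'(\rho_h))\operatorname{div}_hu_h-D_b . \tag{5.4}$$
The source $g_h$ is bounded in $L^1$ by (2.5).

On each cell, $d\le h^\alpha+|v_h|+|v_h-u_h|+Ch|\nabla_hu_h|$. Therefore
$$|j_h|\le\epsilon_h|v_h|+j_h',\qquad \|j_h'\|_{L^2}\lesssim h+h^\alpha\|[B_h]\|_{L^2}\lesssim\kappa^{1/2}. \tag{5.5}$$
Here $\epsilon_h=C(|B_h-\tilde B_h|+|[B_h]|)$ is bounded and tends to zero in $L^2$.

### 5.2 The convective term

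Fix $r$ and a test function $\varphi$. By (5.3) and (5.4), the functions $(\varphi M_h)*\vartheta_r$ and $(\varphi\tilde B_h)*\vartheta_r$ are bounded in $L^\infty\cap W^{1,1}$ in space-time. They therefore converge strongly in every $L^s$ with $s<\infty$.

Splitting $w_h=w_h*\vartheta_r+(w_h-w_h*\vartheta_r)$ now shows that
$$\overline{Bw}=\overline B\,\overline w\quad\text{whenever $w_h$ is locally bounded in }L^q_tW^{1,q}_x. \tag{5.6}$$
The same splitting, together with Lemma 6, gives $M_h\otimes v_h\rightharpoonup\overline m\otimes u$.

By (5.6), $T_k(\rho_h)\hat u_h\rightharpoonup\overline{T_k}\,u$. By (2.4),
$$\|m_h-T_k(\rho_h)\hat u_h\|_{L^1}\lesssim k^{(1-\gamma)/2},\qquad \|\rho-\overline{T_k}\|_{L^1}\lesssim k^{1-\gamma}.$$
Hence $\overline m=\rho u$, and
$$m_h\otimes\hat u_h\rightharpoonup\rho u\otimes u\quad\text{locally in }L^1. \tag{5.7}$$
Passing to the limit in (2.10) gives the continuity equation.

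### 5.3 The momentum potential

Fix an interval $I_0\Subset(0,T)$, an open set $O\Subset\Omega$, and $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near $\overline O$. Write $\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$ on $\mathbb R^3$, and set
$$\Phi_h=\Delta^{-1}\operatorname{div}(\zeta M_h),\qquad \Gamma_h=(\partial_t+v_h\cdot\nabla)\Phi_h .$$
Through Section 5.5 we work on $I_0\times O$. By duality, (5.2) shows that $\Phi_h$ is bounded in $L^{q_0'}$, where $q_0'>2$.

Calderón's commutator theorem [Ca] states that
$$\|[v,\mathcal R_{ij}]f\|_{W^{1,q_0}}\lesssim\|v\|_{H^1}\|f\|_s,\qquad \frac1{q_0}=\frac12+\frac1s .$$
By duality and (5.2), all components of the following commutators satisfy
$$\|[v_h,\mathcal R](\zeta M_h)\|_{L^q}\lesssim1,\qquad \|[v_h,\mathcal R](\zeta M_h-(\zeta M_h)*\vartheta_r)\|_{L^q}\lesssim r^{\delta'}. \tag{5.8}$$
Since $\zeta M_h\otimes v_h$ is bounded in $L^q$, it follows that
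$$|v_h||\nabla\Phi_h|\ \text{ is bounded in }L^q. \tag{5.9}$$

Test $\Delta\Phi_h=\operatorname{div}(\zeta M_h)$ with the truncation of $\Phi_h$ at heights $\pm l$. By (2.8),
$$\iint_{\{|\Phi_h|\le l\}}|\nabla\Phi_h|^2\lesssim l\,(1+h^{-1}\|[m_h]\|_{L^1})\lesssim l\kappa^{-1/2}. \tag{5.10}$$

Now multiply (5.3) by $\zeta$ and apply $\Delta^{-1}\operatorname{div}$. With $\nu=\mu+\lambda$, we obtain
$$\Gamma_h=-p_h+\nu\operatorname{div}_hu_h+\mathcal C_h+\Xi_h+Y_h-\mathcal R:(\zeta F_h'), \tag{5.11}$$
where
$$\mathcal C_h=\sum_{i,j}[v_{h,j},\mathcal R_{ij}](\zeta M_{h,i}),\qquad 
\Xi_h=\mu(\mathcal R-I):\big(\zeta(\nabla_hu_h-\nabla v_h)\big),$$
$$Y_h=\Delta^{-1}\operatorname{div}(\mathbb T_h\nabla\zeta)-\mu\mathcal R:(v_h\otimes\nabla\zeta).$$
The sources in $Y_h$ are supported away from $O$ and are bounded in $L^q_tL^1_x$. So $Y_h$ is bounded in $L^q_tW^{1,\infty}(O)$. In particular, $\Gamma_h+p_h$ is bounded in $L^q$.

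**Lemma 7.** *Let $\varphi\in C_c^\infty(I_0\times O)$ and let $\Psi$ be smooth. Let $H\in C^\infty(\mathbb R)$ have compactly supported derivative. Then*
$$\limsup_{h\to0}\Big|\iint\varphi\tilde B_hH'(\Phi_h-\Psi)\big(\Gamma_h-(\partial_t+v_h\cdot\nabla)\Psi\big)\Big|\le C_\varphi\|H\|_\infty\limsup_{h\to0}\big(\|g_h\|_{L^1}+\|B_h\|_{L^2}\big).$$
*The constant $C_\varphi$ is independent of $b$, $H$ and $\Psi$.*

*Proof.* Test (5.4) with $\varphi H(\Phi_h-\Psi)$. The terms containing $g_h$ and $\tilde B_h(\partial_t+v_h\cdot\nabla)\varphi$ give the right side.

We have $j_h\to0$ in $L^1$, so the only other term to consider is $\varphi H'(\Phi_h-\Psi)\,j_h\cdot\nabla\Phi_h$. Split it using (5.5). The part with $\epsilon_h|v_h|$ tends to zero by (5.9). The part with $j'_h$ is $O(\kappa^{1/2}\kappa^{-1/4})$ by (5.10). $\square$

### 5.4 The pressure does not concentrate

Let $\varphi\ge0$. Choose $H$ as in Lemma 7, with $H(z)=z$ for $|z|\le l$, $0\le H'\le1$ and $|H|\le2l$. Integration by parts gives
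$$\iint\varphi(1-H'(\Phi_h))\Gamma_h=-\iint(\Phi_h-H(\Phi_h))\big(\partial_t\varphi+\operatorname{div}(\varphi v_h)\big).$$
Recall that $\Phi_h$ is bounded in $L^{q_0'}$ with $q_0'>2$, and that $\Gamma_h+p_h$ is bounded in $L^q$. Hence, for some $c>0$,
$$\iint\varphi\,p_h(1-H'(\Phi_h))\lesssim l^{-c}.$$

Next take $b(z)=b_1(z/k)$, where $0\le b_1\le1$, $b_1=0$ on $[0,1]$, and $b_1=1$ on $[2,\infty)$. By (2.4) and (2.5), $\|g_h\|_{L^1}+\|B_h\|_{L^2}\lesssim k^{-\gamma/2}$. Lemma 7 with $\Psi=0$ gives
$$\limsup_{h\to0}\iint\varphi\,p_h\tilde B_hH'(\Phi_h)\lesssim lk^{-\gamma/2}+k^{-c}.$$

Add the two estimates, and let first $k\to\infty$ and then $l\to\infty$. On each time step $p_h$ is constant in time, and the time mean of $\tilde B_h$ is at least $B_h/2$. Therefore, for every compact $Q$,
$$\lim_{k\to\infty}\limsup_{h\to0}\iint_Qp_h1_{\{\rho_h\ge2k\}}=0 .$$
Thus $p_h$ and $\Gamma_h$ are locally equi-integrable.

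### 5.5 The effective viscous flux

Fix $b=T_k$. By (5.9) and (5.11), $\Phi_h$ is locally bounded in $W^{1,1}$ in space-time. Since it is also bounded in $L^{q_0'}$, it converges locally in $L^2$ to some $\Phi$. Consequently
$$\overline\Gamma=\partial_t\Phi+\operatorname{div}(\Phi u)-\Phi\operatorname{div}u\in L^1_{\rm loc}.$$
Lemma 7 and (5.6) give
$$\Big|\iint\varphi H'(\Phi-\Psi)\big(\overline{B\Gamma}-\overline B(\partial_t+u\cdot\nabla)\Psi\big)\Big|\le C_{\varphi,k}\|H\|_\infty. \tag{5.12}$$

The DiPerna–Lions commutator lemma [DL] states that, for $f\in L^2_{\rm loc}$ and $u\in L^2H^1$,
$$\operatorname{div}((f*\vartheta_r)u)-\operatorname{div}(fu)*\vartheta_r\to0\quad\text{in }L^1_{\rm loc}.$$
Mollify $\Phi$ in space, and then at a much smaller scale in time. This gives smooth functions $\Psi_j\to\Phi$ in $L^2_{\rm loc}$ with $(\partial_t+u\cdot\nabla)\Psi_j\to\overline\Gamma$ in $L^1_{\rm loc}$.

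Insert these in (5.12) and let $j\to\infty$. Then let $\|H\|_\infty\to0$ while keeping $H'(0)=1$. We obtain
$$\overline{B\Gamma}=\overline B\,\overline\Gamma .$$

The same product rule holds for each of the last four terms of (5.11).

- For $Y_h$ it is (5.6).
- The term containing $F_h'$ tends to zero strongly.
- By (5.8), $\mathcal C_h$ is within $O(r^{\delta'})$ in $L^q$ of the commutator formed with $(\zeta M_h)*\vartheta_r$. For fixed $r$ this commutator is bounded in $L^2H^1$, so (5.6) applies.
- By (5.1), $\Xi_h$ is bounded in $L^2$ and is $O(h)$ in $L^2H^{-1}$. Splitting $B_h=(B_h-B_h*\vartheta_h)+B_h*\vartheta_h$ gives $|\iint\varphi B_h\Xi_h|\lesssim\|[B_h]\|_{L^2}+h\to0$.

Since $I_0$ and $O$ were arbitrary, we have proved the flux identity
$$\overline{pT_k}-\overline p\,\overline{T_k}=\nu\big(\overline{T_k\operatorname{div}u}-\overline{T_k}\operatorname{div}u\big)\quad\text{a.e. in }(0,T)\times\Omega. \tag{5.13}$$

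### 5.6 Strong convergence of the density

We follow [FNP], keeping track of the numerical sources.

*Oscillation bound.* Put $O_k=\limsup_h\|T_k(\rho_h)-T_k(\rho)\|_{L^{\gamma+1}}$. The left side of (5.13) equals
$$\overline{(p_h-a\rho^\gamma)(T_k(\rho_h)-T_k(\rho))}+(\overline p-a\rho^\gamma)(T_k(\rho)-\overline{T_k}).$$
The second term is nonnegative, because the pressure is convex and $T_k$ is concave. The first is at least $a\,\overline{|T_k(\rho_h)-T_k(\rho)|^{\gamma+1}}$. The integral of the right side of (5.13) is at most $CO_k$. Hence
$$\sup_kO_k<\infty,\qquad \overline{T_k\operatorname{div}u}\ge\overline{T_k}\operatorname{div}u. \tag{5.14}$$

*Renormalization.* For $t<0$, extend all densities by their initial values, and all velocities and fluxes by zero. The limit of (5.4) is
$$\partial_t\overline{T_k}+\operatorname{div}(\overline{T_k}u)=G_k+n_k,\qquad G_k=\overline{(T_k-\rho T_k')\operatorname{div}u}.$$
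Here $n_k$ is a measure of total variation $O(k^{1-\gamma})$, by (2.5).

Let $b\in C^1[0,\infty)$ have compactly supported derivative. Mollify as in Section 5.5 and use the chain rule. Then $b(\overline{T_k})$ satisfies the renormalized equation with right side $b'(\overline{T_k})G_k$, plus a measure of total variation $O(k^{1-\gamma})$.

We have $0\le T_k(z)-zT_k'(z)\le T_k(z)1_{\{z\ge k\}}$. Where $b'(\overline{T_k})\ne0$, we also have $T_k(\rho_h)\le C_b+|T_k(\rho_h)-\overline{T_k}|$. So (5.14) and Hölder's inequality give
$$\|b'(\overline{T_k})G_k\|_{L^1}\lesssim\sup_h|\{\rho_h\ge k\}|^{\frac12-\frac1{\gamma+1}}\to0\qquad(k\to\infty).$$
Thus $\rho$ satisfies the renormalized equation, with datum $\rho_0$.

*Entropy comparison.* For large $z$ the function $L_k$ is affine. Approximate it by $L_k(z+\epsilon)$, and use the renormalized equation and conservation of mass. For a.e. $t$ this gives
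$$\int L_k(\rho(t))+\int_0^t\!\!\int T_k(\rho)\operatorname{div}u=\int L_k(\rho_0).$$
Since $D_{L_k}\ge0$, the limit of the integral of (2.1) is
$$\int\overline{L_k}(t)+\int_0^t\!\!\int\overline{T_k\operatorname{div}u}\le\int L_k(\rho_0).$$
Subtract these, use (5.14), and integrate in time:
$$0\le\iint\big(\overline{L_k}-L_k(\rho)\big)\lesssim\|T_k(\rho)-\overline{T_k}\|_{L^2}.$$
The right side tends to zero as $k\to\infty$, by interpolation between $L^1$ and the $L^{\gamma+1}$ bound in (5.14). The middle term is nondecreasing in $k$, because $L_{k+1}-L_k$ is convex. It therefore vanishes for every $k$.

Since $L_k$ is convex, and strictly convex on $[0,k]$, the Young measure of $\rho_h$ is a Dirac mass almost everywhere. Thus $\rho_h\to\rho$ in $L^1$. By Section 5.4 the convergence also holds locally in $L^\gamma$.

### 5.7 End of the proof of Theorem 1

We pass to the limit in (2.11), using (5.7) and the convergence of the pressure. The tensor $A_h$ is bounded in $L^\infty_tL^1_x$, so we may use test functions that do not vanish at $t=0$. This gives the momentum equation with datum $m_0$. The energy inequality follows from (2.3) by lower semicontinuity.

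Finally, the strong convergence of the density gives $\sqrt{\rho_h}\,\hat u_h\rightharpoonup\sqrt\rho\,u$ in $L^2$. The trace of (5.7) shows that this convergence is locally strong. Hence $m_h\to\rho u$ in measure, and so in $L^1$ by the bound in $L^{2\gamma/(\gamma+1)}$. $\square$
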